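\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\n}{\nabla}
\newcommand{\ka}{\kappa}
\newcommand{\de}{\delta}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Minimal submanifolds of constant scalar curvature in the Euclidean spheres: an extension theorem and Bryant's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

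\begin{abstract}
Let $M^n\subset S^{n+m}$ be a minimal submanifold whose second fundamental form $B$ has constant length. We prove that $M$, however small, extends to a complete minimal submanifold with the same constant $|B|$. This holds in every dimension and codimension. We deduce Bryant's conjecture: every piece of a minimal hypersurface of constant scalar curvature in $S^4$ is isoparametric. We also show that, for fixed $n$ and $m$, the possible values of $|B|^2$ form a finite union of points and closed intervals. The proof combines the iterated Simons identities with differential algebra and resolution of singularities.
\end{abstract}

\tableofcontents

\section{Introduction}

The rigidity theory of minimal submanifolds $M^n\subset S^{n+m}$ grew out of the pinching theorem of J. Simons \cite{Si} for the squared norm $|B|^2$ of the second fundamental form. Its equality case is due to Chern--do Carmo--Kobayashi \cite{CDK} and B. Lawson \cite{La}. Z. Q. Lu \cite{Lu} refined it by means of the eigenvalues $\lambda_1\ge\cdots\ge\lambda_m$ of the fundamental matrix, whose trace is $|B|^2$. Liu--Yang \cite{LY1,LY2} then showed that a compact $M$ with
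$$\lambda_1+\cdots+\lambda_{\min\{n,m\}}+\lambda_2\le n$$
is a great sphere, a Clifford torus or a Veronese manifold. Recently Ge--Jia--Li \cite{GJL} proved the sharp bound $\max|B|^2\ge n$ for compact $M$ with $n\ge3$ and $B\not\equiv0$.

Behind these theorems stands the problem of S. S. Chern: describe the minimal submanifolds with constant $|B|^2$, or equivalently with constant scalar curvature, and find the possible constants. Chern conjectured that the constants attained by compact submanifolds form a discrete set. This is true for surfaces, by R. Bryant \cite{Br}, and for hypersurfaces of $S^4$, by Peng--Terng \cite{PT} and S. Chang \cite{Ch}. Firester--Tsiamis \cite{FT} disproved it for $n\ge3$ and $m\ge4$. For hypersurfaces of dimension $n\ge4$ it is open. The most recent estimates of the second gap, by Cheng--Li--Wei--Yin \cite{CLWY} and Li--Xu--Xu--Zhao \cite{LXXZ}, treat complete hypersurfaces.

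The equations of Chern's problem are overdetermined, so one may ask whether a global hypothesis is needed at all. The classifications in \cite{CDK} and \cite{Br} are local. Most later results are not, since they integrate over $M$ or pass to an extremum of a curvature function. Even in $S^4$ the local statement has been a conjecture, due to Bryant (see \cite{Ch,SWY}). Our first theorem shows that the local problem and the complete problem are the same.

\begin{thm}\label{A}
Let $x:M^n\to S^{n+m}$ be a minimal immersion of a connected manifold, with $|B|^2$ constant. Then there are a complete connected Riemannian manifold $\hat M^n$, a minimal isometric immersion $\hat x:\hat M\to S^{n+m}$ with the same constant $|B|^2$, and a local isometry $\iota:M\to\hat M$ such that $x=\hat x\circ\iota$.
\end{thm}

The closest earlier extension theorems that we know are those of N. Wallach \cite{Wa}, for minimal immersions of open pieces of spheres and other homogeneous spaces, and of D. Hulin \cite{Hu}, for K\"ahler--Einstein submanifolds of complex projective space. In Theorem \ref{A} only the scalar curvature of the induced metric is prescribed.

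The key step is to show that every formal power series solution converges, on a ball whose radius depends only on $n$, $m$ and a bound for $|B|^2$. Iterating Simons' identity expresses $|\n^jB|^2$ through derivatives of lower order. This bounds each Taylor coefficient, but gives no evident control of their growth. It also confines the highest derivatives to a sphere. Since a real sphere contains no line, we find that the solutions fall into finitely many algebraic families of finite dimension. On a resolution of such a family, the Taylor coefficients are rational functions with poles along one fixed normal crossings divisor. Being bounded at real points, they have no poles near those points. The maximum principle then gives uniform Cauchy estimates.

In the second part of the paper we use this result to apply the maximum principle on the space of all local solutions. This proves Bryant's conjecture.

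\begin{thm}\label{B}
Let $M^3\to S^4$ be a connected minimal hypersurface with constant scalar curvature, not assumed to be complete. Then its image is an open subset of one of the following:
\begin{itemize}
\item a great sphere, with $|B|^2=0$;
\item a Clifford torus $S^1(\sqrt{1/3})\times S^2(\sqrt{2/3})$, with $|B|^2=3$;
\item a minimal Cartan hypersurface, with $|B|^2=6$.
\end{itemize}
\end{thm}

The pointwise part of the proof follows the method of Peng--Terng \cite{PT} and Chang \cite{Ch}; complete hypersurfaces were studied by Q.-M. Cheng \cite{Cg}. We give all the computations, so that no global hypothesis is hidden in them.

Finally, let $\cS_{n,m}$ be the set of constant values of $|B|^2$ on minimal submanifolds $M^n\subset S^{n+m}$. By Theorem \ref{A}, it does not matter whether $M$ is required to be complete.

\begin{thm}\label{C}
Fix $n$ and $m$.
\begin{itemize}
\item[(i)] The set $\cS_{n,m}$ is a finite union of points and closed intervals, one of which may be unbounded. Its boundary points are algebraic numbers.
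\item[(ii)] There is an integer $k$ such that two minimal submanifolds $M^n\subset S^{n+m}$ with constant $|B|^2$, having contact of order $k$ at a point, coincide near that point.
\item[(iii)] If $n\ge3$, then $\cS_{n,m}\cap(0,n)=\varnothing$.
\end{itemize}
\end{thm}

Part (iii) is the local form of the sharp gap of \cite{GJL}, and uses that theorem. In the same way, the gap theorems of \cite{CLWY,LXXZ} now hold for arbitrarily small pieces of hypersurfaces. By (i), Chern's conjecture can fail for given $(n,m)$ only if a whole interval of values is attained by complete examples. To prove it, even with finitely many values, it would suffice to exclude any dense set of values from $\cS_{n,m}$. We do not achieve this for hypersurfaces of dimension $n\ge4$.

\section{Preliminaries}

\subsection{Notation and Simons' identity}

Let $M^n\to S^{n+m}$ be a minimal immersion, so that the mean curvature vector $H$ vanishes. We write $\n$ for all induced connections, and $A^\alpha$ for the shape operators of an orthonormal normal frame. Simons' identity reads
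\begin{equation}\label{simons}
\Delta A^\alpha=nA^\alpha-\sum_\beta\langle A^\alpha,A^\beta\rangle A^\beta-\sum_\beta[A^\beta,[A^\beta,A^\alpha]].
\end{equation}
We call $M$ a \emph{solution} with constant $s$ if $|B|^2\equiv s$. Minimal submanifolds of the sphere are real analytic.

By the Gauss and Ricci equations, the curvatures of the tangent and normal bundles are polynomials in $B$. Differentiate \eqref{simons} $j$ times and commute derivatives. It follows that $\Delta\n^jB$ is a universal linear combination, with rational coefficients, of contractions of tensor products of $B,\dots,\n^jB$.

\begin{lem}\label{bochner}
For every $j\ge0$, each solution satisfies
$$|\n^jB|^2=P_j,$$
where $P_0=s$ and, for $j\ge1$, $P_j$ is a universal rational linear combination of complete contractions of tensor products of $B,\dots,\n^{j-1}B$.
\end{lem}

\begin{proof}
Assume the statement for $j$. Then
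$$|\n^{j+1}B|^2=\tfrac12\Delta P_j-\langle\Delta\n^jB,\n^jB\rangle.$$
The last term involves only $B,\dots,\n^jB$. In each term of $\Delta P_j$, either two factors are differentiated once each, or the Laplacian falls on one factor $\n^iB$ with $i<j$. In both cases we again obtain an expression in $B,\dots,\n^jB$.
\end{proof}

\subsection{Results from algebra}

We use the following two theorems.

\begin{thm}[Ritt--Raudenbush; see {\cite[Chapter III]{Ko}}]\label{ritt}
Let $\cR$ be a commutative $\Q$-algebra with finitely many commuting derivations, generated by finitely many elements and their derivatives. Then the radical differential ideals of $\cR$ satisfy the ascending chain condition.
\end{thm}

\begin{thm}[Hironaka \cite{Hi}]\label{hironaka}
Let $Y$ be an integral affine variety over $\Q$, and let $\sigma\ne0$ be a regular function such that $Y^\circ=\{\sigma\ne0\}$ is smooth. Then there are a smooth variety $Z$ and a proper birational morphism $Z\to Y$ over $\Q$, which is an isomorphism over $Y^\circ$, such that $Z\setminus Y^\circ$ is a divisor with simple normal crossings.
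\end{thm}

The components of this divisor are smooth over $\Q$. Hence every point of $Z(\R)$ is the center of holomorphic coordinates on $Z(\C)$, real on $Z(\R)$, in which $\sigma$ is a monomial times a nowhere vanishing function.

\subsection{Examples}

By E. Cartan \cite{Ca}, a connected minimal hypersurface of $S^4$ with constant principal curvatures lies in one of the three hypersurfaces of Theorem \ref{B}. The last one is the tube of radius $\pi/2$ about the Veronese surface. Its principal curvatures are $0,\pm\sqrt3$.

The constancy of $|B|^2$ cannot be dropped from Theorem \ref{A}. The suspension of a Clifford torus is minimal, and its curvature is unbounded near the two poles. By analyticity, no piece of it extends to a complete minimal submanifold.

\section{Proof of Theorem 1.1}

\subsection{Formal solutions}

We use stereographic coordinates $(y,u)\in\R^n\times\R^m$, in which the metric of the sphere is
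$$4(1+|y|^2+|u|^2)^{-2}(|dy|^2+|du|^2).$$
For a graph $u=u(y)$, regard $s$, the $y_i$ and the partial derivatives $u^\alpha_I$ as independent variables, where $I$ runs over all multi-indices. Write $u^{(k)}=(u_I^\alpha)_{|I|=k}$, and put
$$\omega=(1+|y|^2+|u|^2)\det\Big(\de_{ij}+\sum_\alpha u^\alpha_iu^\alpha_j\Big),\qquad
\cR=\Q[s,y_i,u^\alpha_I][\omega^{-1}].$$
The coordinate components of the induced metric, of its inverse, of $H$ and of every $\n^jB$ belong to $\cR$. For $k\ge1$, let $\cR_k$ be the subalgebra generated by $s,y,\omega^{-1},u,u^{(1)},\dots,u^{(k)}$. The total derivatives $D_1,\dots,D_n$, with $D_is=0$, are commuting derivations of $\cR$.

A \emph{point} $p$ is an assignment of real values to all the variables. Since $\omega(p)\ge1$, it is the same thing as a homomorphism $\cR\to\R$. It determines the Taylor homomorphism
$$T_p:\cR\to\R[[t_1,\dots,t_n]],\qquad T_pF=\sum_I(D^IF)(p)\,\frac{t^I}{I!},$$
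which carries $D_i$ to $\partial/\partial t_i$. The set of \emph{formal solutions} is
$$\cX=\{p:\ T_pH=0,\ T_p(|B|^2-s)=0\}.$$
It is closed in the topology of convergence of each variable.

\begin{lem}\label{bounded}
\begin{itemize}
\item[(i)] For each $k\ge2$ there is $E_k\in\cR_k$ with $T_pE_k=0$ for all $p\in\cX$, having the following form. It is of degree two in $u^{(k)}$, and its quadratic part $Q_k$ has coefficients in $\cR_1$ and is positive definite at every point.
\item[(ii)] If $s,y,u,u^{(1)}$ are bounded on a subset of $\cX$, then so is every $F\in\cR$.
\end{itemize}
\end{lem}

\begin{proof}
Take $E_k=|\n^{k-2}B|^2-P_{k-2}$. A formal solution is the Taylor series of a smooth graph on which the two equations hold to infinite order at one point. The proof of Lemma \ref{bochner} therefore gives $T_pE_k=0$.

Modulo $\cR_{k-1}$, the component $(\n^{k-2}B)_{i_1\cdots i_k}$ is the normal projection of the vector $(0,u_{i_1\cdots i_k})$. This projection is injective on $\{0\}\times\R^m$. Since $P_{k-2}\in\cR_{k-1}$, we obtain (i). Now $E_k=0$ bounds $u^{(k)}$ in terms of the lower variables, and (ii) follows by induction.
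\end{proof}

\subsection{Finiteness of the order}

Call $\cY\subset\cX$ \emph{differentially closed} if it is defined in $\cX$ by equations of the form $T_pF=0$. Such a set is determined by the radical differential ideal
$$I(\cY)=\{F\in\cR:\ T_pF=0\text{ for all }p\in\cY\}.$$
By Theorem \ref{ritt}, differentially closed sets satisfy the descending chain condition.

Suppose that $\fp=I(\cY)$ is prime. Let $K$ be the fraction field of $\cR/\fp$, and let $K_k$ be the subfield generated by $\cR_k$.

\begin{lem}\label{finite}
For all sufficiently large $k$, we have $K_k=K_{k-1}$.
\end{lem}

\begin{proof}
The first step is the usual argument with the symbol module. For $k\ge2$, let $\cM_k$ be the $K$-span of the symbols
$$\Big(\sum_{|I|=k}\frac{\partial F}{\partial u^\alpha_I}\,\xi^I\Big)_{1\le\alpha\le m},\qquad F\in\fp\cap\cR_k,$$
in the degree $k$ part of $K[\xi_1,\dots,\xi_n]^m$. By the Jacobian criterion in characteristic zero, the codimension of $\cM_k$ is the transcendence degree $e_k$ of $K_k$ over $K_{k-1}$. The symbol of $D_iF$ is $\xi_i$ times that of $F$. So $\bigoplus_k\cM_k$ is a submodule, and Hilbert's basis theorem gives $\cM_k=\sum_i\xi_i\cM_{k-1}$ for large $k$. Fix such a $k$.

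The equations $D_iF=0$, for $F\in\fp\cap\cR_{k-1}$, are affine linear in $u^{(k)}$ with coefficients in $K_{k-1}$. By the choice of $k$, they define an affine space $L$ of dimension $e_k$ over $K_{k-1}$. The class of $u^{(k)}$ is a point of $L$ of transcendence degree $e_k$, hence a generic point. Therefore $E_k$ vanishes identically on $L$.

If $e_k>0$, then $L$ contains a line, whose direction $v\ne0$ satisfies $Q_k(v)=0$. After clearing denominators, $v$ has entries in $\cR/\fp$. Choose $p\in\cY$ with $T_pv\ne0$, and let $v_0(t)$ be the nonzero homogeneous part of $T_pv$ of lowest degree. The lowest part of the equation $T_p(Q_k(v))=0$ says that the form $Q_k$ at $p$ vanishes on $v_0(t)$. This contradicts its positivity. Hence $L$ is a single point, defined over $K_{k-1}$.
\end{proof}

\subsection{Convergence of formal solutions}

By a \emph{family} we mean a smooth variety $Z$ over $\Q$, together with a map $\phi:Z(\R)\to\cX$, having the following properties.
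\begin{itemize}
\item[(a)] For each $F\in\cR$, the function $F\circ\phi$ is given by a rational function over $\Q$ which is regular at every real point.
\item[(b)] Each real point has a neighborhood on which $|u_I\circ\phi|\le I!\,\Lambda^{|I|+1}$ for all $I$, with $\Lambda$ independent of $I$.
\item[(c)] For each $C$, the subset of $Z(\R)$ on which $|s|,|y|,|u|,|u^{(1)}|\le C$ is compact.
\end{itemize}

\begin{pro}\label{families}
The set $\cX$ is covered by the images of finitely many families.
\end{pro}

\begin{proof}
Suppose not, and let $\cY$ be a minimal differentially closed set that cannot be so covered. Then $\cY$ is nonempty and is not the union of two proper differentially closed subsets. As $\R[[t]]$ is a domain, $\fp=I(\cY)$ is prime.

\emph{Step 1: the regular part.} Choose $k$ as in Lemma \ref{finite}. Let $\mathcal A$ be the image of $\cR_{k-1}$ in $K$, and let $Y=\operatorname{Spec}\mathcal A$. There is a nonzero $\sigma\in\mathcal A$ such that $Y^\circ=\{\sigma\ne0\}$ is smooth and $\mathcal A[\sigma^{-1}]$ contains the image of $\cR_k$. Then $\mathcal A[\sigma^{-1}]$ is stable under the $D_i$, and so it contains $\cR/\fp$.

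Thus each real point of $Y^\circ$ defines a homomorphism $\cR\to\R$ vanishing on $\fp$, and hence an element of $\cX$. Moreover, the $D_i$ are commuting holomorphic vector fields on $Y^\circ(\C)$, and $u_I=D^Iu$. On a compact set $\Gamma\subset Y^\circ(\C)$, their joint flow is defined for complex times in a fixed polydisc. Cauchy's inequalities give a constant $\Lambda$, depending on $\Gamma$, such that
\begin{equation}\label{cauchy}
|u_I|\le I!\,\Lambda^{|I|+1}\quad\text{on }\Gamma,\text{ for all }I.
\end{equation}

\emph{Step 2: removal of the poles.} Let $Z\to Y$ be as in Theorem \ref{hironaka}. About a real point of $Z$, take coordinates $\zeta_1,\zeta_2,\dots$ as described after that theorem, defined near a closed polydisc $\Pi$. Every $F\in\cR$ has the form $G/\zeta^J$ near $\Pi$, where $G$ is holomorphic. We may assume that $\zeta_i$ does not divide $G$ whenever $J_i>0$.

The functions $s,y,u,u^{(1)}$ are regular on $Y$, so they are bounded on $\Pi$. By Lemma \ref{bounded}(ii), $F$ is bounded on $\Pi\cap Y^\circ(\R)$. If some $J_i$ were positive, then $G$ would be nonzero at some real interior point of $\Pi$ with $\zeta_i=0$, and $F$ would be unbounded near it. Hence $F$ is holomorphic on $\Pi$. In particular, this rational function is regular at the center of $\Pi$.

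Since $Y^\circ(\R)$ is dense in $Z(\R)$ and $\cX$ is closed, we obtain a map $\phi:Z(\R)\to\cX$ satisfying (a). The polydisc $\Pi$ does not depend on $F$, and its distinguished boundary $\Gamma$ is a compact torus contained in $Y^\circ(\C)$. By the maximum principle, \eqref{cauchy} holds throughout $\Pi$. This is (b). On the set in (c), the generators of $\mathcal A$ are bounded by Lemma \ref{bounded}(ii). Since $Z\to Y$ is proper, that set is compact. So $(Z,\phi)$ is a family.

\emph{Step 3: the image of the family.} Let $p\in\cY$ satisfy $T_p\sigma\ne0$. Restrict $T_p$ to a real line through $t=0$ on which $T_p\sigma$ is not identically zero. This gives a homomorphism
$$\gamma:\cR/\fp\to\R[[\tau]],\qquad \gamma(\sigma)\ne0,\qquad \gamma(F)|_{\tau=0}=F(p).$$
Its restriction to $\mathcal A$ is a formal arc in $Y$ whose generic point lies in $Y^\circ$. By the valuative criterion of properness, the arc lifts to $Z$. Let $z\in Z(\R)$ be the center of the lift.

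For $F\in\cR$, write $\sigma^jF=G$ in $K$, with $G\in\mathcal A$. Since $F$ is regular at $z$, we may pull this identity back along the lifted arc and cancel $\gamma(\sigma)^j$. So the pullback of $F$ is $\gamma(F)$. At $\tau=0$ this gives $F(\phi(z))=F(p)$, and therefore $p=\phi(z)$.

The remaining points of $\cY$ satisfy $T_p\sigma=0$. They form a proper differentially closed subset, because $\sigma\ne0$ in $\cR/\fp$. By minimality, this subset is covered by finitely many families. Hence so is $\cY$, a contradiction.
\end{proof}

Call $p\in\cX$ \emph{normalized} if $y$, $u$ and $u^{(1)}$ vanish at $p$. After a rotation of the sphere, every solution is, near any of its points, the graph of the Taylor series of a normalized formal solution. Properties (b) and (c) give the following conclusion.

\begin{cor}\label{uniform}
For every $C$, the normalized formal solutions with $s\le C$ form a compact set. There is $\Lambda=\Lambda(n,m,C)$ such that they all satisfy $|u_I|\le I!\,\Lambda^{|I|+1}$ for all $I$. In particular, they converge to actual solutions on a ball of fixed radius.
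\end{cor}

\subsection{Completeness of the analytic continuation}

Let $x:M\to S^{n+m}$ be a solution with constant $s$. Consider the set of all germs of $n$-dimensional embedded solutions with this constant. Give it the usual topology, in which the germs of one embedded solution at its various points form an open set. By the identity theorem, it is a Hausdorff analytic manifold. The map $\hat x$ sending a germ to its base point is a minimal immersion with $|B|^2\equiv s$.

Let $\iota$ send a point of $M$ to the germ of $x$ there, and let $\hat M$ be the component containing $\iota(M)$, with the induced metric. Then $\iota$ is a local isometry and $x=\hat x\circ\iota$.

By Corollary \ref{uniform}, there is $r>0$ such that every germ in $\hat M$ is, after a rotation, the germ at $y=0$ of a solution graph defined near $\{|y|\le r\}$. The germs of this graph over $\{|y|\le r\}$ form a compact neighborhood of the given germ. A curve starting at the given germ must reach $|y|=r$ before leaving this neighborhood, and so has length at least $2\arctan r$. Thus all closed balls of radius $\arctan r$ in $\hat M$ are compact, and $\hat M$ is complete. This proves Theorem \ref{A}. \qed

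\begin{rem}
Apart from analyticity, minimality was used only to express $\Delta B$ as a polynomial in $B$. Both facts remain true when $\n H=0$. Replacing the equation $H=0$ by $\n H=0$ in the definition of $\cX$, we obtain Theorem \ref{A} for submanifolds with parallel mean curvature and constant scalar curvature.
\end{rem}

\section{Hypersurfaces in $S^4$ and the proof of Theorem 1.2}

\subsection{Pointwise identities}

In this section $n=3$ and $m=1$. Let $A=(h_{ij})$ be the shape operator of a solution, and let $h_{ijk},h_{ijkl},\dots$ be the components of its covariant derivatives. At the point under consideration we take $h_{ij}=\ka_i\de_{ij}$. Put
$$d=s-3,\qquad f=\tr A^3=3\ka_1\ka_2\ka_3,\qquad \Phi=\sum h_{ijkl}^2,\qquad N_{kl}=\sum_{i,j}h_{ijk}h_{ijl}.$$
Simons' identity gives
\begin{equation}\label{s1}
\Delta A=-dA,\qquad |\n A|^2=sd.
\end{equation}
We assume $s>3$ until the last subsection. Differentiating $\tr A=0$ and $|A|^2=s$, we get
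\begin{equation}\label{s2}
\sum_ih_{iik}=\sum_i\ka_ih_{iik}=0,\qquad \sum_ih_{iikl}=0,\qquad \sum_i\ka_ih_{iikl}=-N_{kl}.
\end{equation}
With $R_{ijkl}=\de_{ik}\de_{jl}-\de_{il}\de_{jk}+h_{ik}h_{jl}-h_{il}h_{jk}$, the Ricci identity is
$$C_{ijkl}:=h_{ijkl}-h_{ijlk}=\sum_e(h_{ej}R_{eikl}+h_{ie}R_{ejkl}).$$
At the point, $C_{ijkl}=(\ka_i-\ka_j)R_{ijkl}$. In particular,
\begin{equation}\label{ricci}
h_{iikk}-h_{kkii}=(\ka_i-\ka_k)(1+\ka_i\ka_k).
\end{equation}
Put $\epsilon_{ijk}=1+\ka_i(\ka_j+\ka_k-\ka_i)$. Differentiating $C$ gives
\begin{equation}\label{dC}
\n_eC_{ijkl}=\epsilon_{ijk}\de_{il}h_{jke}-\epsilon_{ijl}\de_{ik}h_{jle}+(i\leftrightarrow j).
\end{equation}
For each fixed $l$, three successive commutations give
\begin{equation}\label{comm}
h_{ijkll}-h_{llijk}=\n_lC_{ijkl}+\sum_e\big(h_{ejl}R_{eikl}+h_{iel}R_{ejkl}+h_{ije}R_{elkl}\big)+\n_kC_{iljl}.
\end{equation}
Contract with $h_{ijk}$, sum over $l$, and use $\Delta|\n A|^2=0$. The result is the identity of Peng--Terng \cite{PT}, which we write as
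\begin{equation}\label{PT}
\Phi=3sd^2-\sum(2s-c_{ijk})h_{ijk}^2,\qquad c_{ijk}=2(\ka_i^2+\ka_j^2+\ka_k^2)-(\ka_i+\ka_j+\ka_k)^2.
\end{equation}
Note that $c_{123}=2s$.

\subsection{Points with a double principal curvature}

The next lemma corresponds to one of the two cases in Chang's proof \cite{Ch}.

\begin{lem}\label{distinct}
The principal curvatures are distinct at every point.
\end{lem}

\begin{proof}
Suppose that $\ka_1=\ka_2=-\mu$ and $\ka_3=2\mu$, so that $s=6\mu^2$. In this proof the indices $a,b,c,e$ range over $1,2$. By \eqref{s2}, we have $h_{33k}=0$, and the tensors $P_{abc}=h_{abc}$ and $Q_{ab}=h_{ab3}$ are trace free. Put
$$p=|P|^2,\qquad q=|Q|^2,\qquad V_a=\sum P_{abc}Q_{bc}.$$
Then $p+3q=sd>0$. Since $P$ and $Q$ are trace free tensors on a plane,
$$|V|^2=\tfrac12pq,\qquad N_{ab}=(\tfrac12p+q)\de_{ab},\qquad N_{a3}=V_a,\qquad N_{33}=q.$$

Write $\hat h_{ijkl}=6\mu h_{ijkl}$. By \eqref{s2}, $\hat h_{33kl}=-2N_{kl}$. The Ricci identity and the trace condition now give
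\begin{gather*}
\hat h_{33ab}=-(p+2q)\de_{ab},\qquad \hat h_{ab33}=q\,\de_{ab},\qquad \hat h_{33a3}=\hat h_{333a}=-2V_a,\qquad \hat h_{3333}=-2q,\\
\hat h_{abc3}=\hat h_{ab3c}=U_{abc}+\tfrac12(\de_{ab}V_c+\de_{ac}V_b+\de_{bc}V_a),\\
\hat h_{abce}=W_{abce}+\tfrac14(p+2q)(\de_{ab}\de_{ce}+\de_{ac}\de_{be}+\de_{ae}\de_{bc}),
\end{gather*}
where $U$ and $W$ are symmetric and trace free. Summing squares,
$$6s\Phi=|W|^2+4|U|^2+\tfrac{15}2p^2+44pq+40q^2.$$
Here $c_{abc}=-s/2$ and $c_{ab3}=2s$, so \eqref{PT} gives $6s\Phi\le18(p+3q)^2$. Hence
\begin{equation}\label{upper}
|W|^2+4|U|^2\le\tfrac{21}2p^2+64pq+122q^2.
\end{equation}

We next differentiate the constant $|\n A|^2$ twice in the third direction:
\begin{equation}\label{hess}
0=\sum h_{ijk3}^2+\sum h_{ijk}h_{33ijk}+\Theta,\qquad \Theta=\sum h_{ijk}(h_{ijk33}-h_{33ijk}).
\end{equation}
The first term is given by
$$6s\sum h_{ijk3}^2=|U|^2+\tfrac{15}2pq+10q^2.$$

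For the second term, differentiate $|A|^2=s$ three times:
$$3\mu h_{33klr}=-\sum_{i,j}(h_{ijk}h_{ijlr}+h_{ijl}h_{ijkr}+h_{ijr}h_{ijkl}).$$
Thus $6s\sum h_{klr}h_{33klr}=-6\Xi$, where $\Xi=\sum h_{kij}h_{klr}\hat h_{ijlr}$. The terms of $\Xi$ with $k=3$ add up to $W(Q,Q)+\frac12(p+2q)q$, where $W(Q,Q)=\sum W_{abce}Q_{ab}Q_{ce}$. Among the terms with $k\ne3$, those with two factors $P$ give $\frac12(p+2q)p$, the mixed ones give $2pq$, and those with two factors $Q$ give $-2q(p+q)$. The tensors $U$ and $W$ drop out of these three sums, as one sees by writing the trace free tensors in a complex coordinate. So
$$\Xi=W(Q,Q)+\tfrac12p^2+\tfrac32pq-q^2.$$

By \eqref{dC}, the three terms on the right of \eqref{comm} contribute to $\Theta$, in order,
$$2(1-8\mu^2)q,\qquad (1-2\mu^2)(p+4q),\qquad (1-8\mu^2)(p+q)+2(1-2\mu^2)q.$$
Hence $\Theta=-s(p+3q)-\frac d3(2p+9q)$. Since $s^2>sd=p+3q$, we get
$$6s\Theta\le-(p+3q)(10p+36q).$$

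Substituting into \eqref{hess}, we obtain
$$|U|^2-6W(Q,Q)\ge13p^2+\tfrac{135}2pq+92q^2.$$
On the other hand, $6|W(Q,Q)|\le6q|W|\le\frac14|W|^2+36q^2$. So \eqref{upper} gives
$$|U|^2-6W(Q,Q)\le\tfrac{21}8p^2+16pq+\tfrac{133}2q^2.$$
These inequalities force $p=q=0$, a contradiction.
\end{proof}

\subsection{Zeros of the cubic trace}

The following inequality is the pointwise content of the gap theorem of Peng--Terng \cite{PT} in dimension three.

\begin{lem}\label{zero}
If $f$ vanishes at some point, then $s\ge6$.
\end{lem}

\begin{proof}
At that point $(\ka_1,\ka_2,\ka_3)=(-\ka,0,\ka)$, with $2\ka^2=s$. By \eqref{s2}, we may write $h_{11k}=h_{33k}=v_k$ and $h_{22k}=-2v_k$. Then
\begin{align*}
sd&=6h_{123}^2+16(v_1^2+v_3^2)+10v_2^2,\\
N_{22}&=2h_{123}^2+8(v_1^2+v_3^2)+6v_2^2\ \ge\ \tfrac13sd,\\
\sum c_{ijk}h_{ijk}^2&=12s\,h_{123}^2+12s(v_1^2+v_3^2)\ \le\ 2s\cdot sd.
\end{align*}
By \eqref{PT}, $\Phi\le3sd^2=6\ka^2d^2$. From \eqref{s2} and \eqref{ricci},
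$$h_{1122}-h_{3322}=\frac{N_{22}}\ka,\qquad h_{2211}-h_{2233}=\frac{N_{22}}\ka+2\ka,\qquad h_{1133}-h_{3311}=\ka(d+1).$$
Each of these six components occurs three times in $\Phi$. Therefore
$$6d^2\ge\tfrac32\Big(\big(\tfrac23d\big)^2+\big(\tfrac23d+2\big)^2+(d+1)^2\Big),$$
that is, $(d-3)(19d+15)\ge0$. Hence $d\ge3$.
\end{proof}

\subsection{Extrema of the cubic trace}

Consider a critical point of $f$. By \eqref{s2}, Lemma \ref{distinct} and the equations $\sum_i\ka_i^2h_{iik}=0$, all $h_{iik}$ vanish. Thus $6h_{123}^2=sd$ and $N_{kl}=\frac13sd\,\de_{kl}$. From \eqref{s1} and \eqref{PT} we obtain
\begin{equation}\label{crit}
\Delta f=-3df+6\sum\ka_ih_{ijk}^2=-3df,\qquad \Phi=3sd^2.
\end{equation}

\begin{lem}\label{max}
If $s\ge6$, then $f$ has no positive local maximum.
\end{lem}

\begin{proof}
Suppose it has one, and order $\ka_1<\ka_2<\ka_3$ there. Since $|\n A|^2$ is constant and $h_{123}\ne0$, we have $h_{123l}=0$ for all $l$. For distinct $j,k,l$, the Ricci identity gives $h_{jjkl}=h_{jklj}=0$. Then \eqref{s2} shows that $h_{iikl}=0$ for all $i$ whenever $k\ne l$. Putting $X_{ik}=h_{iikk}/d$, we find from \eqref{crit} that
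\begin{equation}\label{norm}
\sum_kX_{kk}^2+3\sum_{i\ne k}X_{ik}^2=3s.
\end{equation}

Let $\tau_k=-f_{kk}/(3d)$ and $\pi_i=\prod_{j\ne i}(\ka_i-\ka_j)$. At the maximum,
\begin{equation}\label{tau}
\tau_k\ge0,\qquad \tau_1+\tau_2+\tau_3=f.
\end{equation}
Together with \eqref{s2}, the equation $f_{kk}=3\sum_i\ka_i^2h_{iikk}-sd\,\ka_k$ is a Vandermonde system. Its solution is
\begin{equation}\label{X}
X_{ik}=\frac{\frac s3(\ka_k-\ka_i)-\tau_k}{\pi_i}.
\end{equation}
Insert this into \eqref{ricci} with $(i,k)=(1,2)$. Using $1+\ka_1\ka_2=(\pi_3-d)/3$ and $d\ge s/2$, we get
\begin{equation}\label{tri}
\begin{aligned}
(\ka_3-\ka_1)\tau_1+(\ka_3-\ka_2)\tau_2&=\frac{(\ka_2-\ka_1)^2}3\Big(\frac{\pi_3^2}d-\pi_3-s\Big)\\
&\le\frac{(\ka_2-\ka_1)^2}3\Big(\frac{2\pi_3^2}s-\pi_3-s\Big).
\end{aligned}
\end{equation}

From now on we use only \eqref{norm}--\eqref{X} and the inequality between the two ends of \eqref{tri}. These are homogeneous when $\ka_i$ and $X_{ik}$ have degree one and $\tau_k$ has degree three. Since $f>0$, we may rescale so that
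$$(\ka_1,\ka_2,\ka_3)=\big(-1+\tfrac t3,\,-\tfrac{2t}3,\,1+\tfrac t3\big),\qquad 0<t<1.$$
Put $a=1-t$, $b=1+t$ and $w=3+t^2$. Then
$$s=\tfrac23w,\qquad f=\tfrac29t(9-t^2),\qquad (\pi_1,\pi_2,\pi_3)=(2a,-ab,2b).$$
Write $\tau_1=a\theta_1/9$, $\tau_2=a\theta_2/9$ and $\theta=\theta_1+\theta_2$. By \eqref{tau} and \eqref{tri},
\begin{equation}\label{triangle}
\theta_1,\theta_2\ge0,\qquad 2\theta_1+b\theta_2\le\frac{2t(1-t)(3+t)(9-t^2)}{w}\le18t-12t^2.
\end{equation}
By \eqref{X}, the matrix $(Y_{ik})=(9bX_{ik})$ is
$$\begin{pmatrix}
-\frac12b\theta_1& b(w-\frac12\theta_2)& b(6-3t-t^2+\frac12\theta)\\[1mm]
2w+\theta_1&\theta_2&-2(3-3t-2t^2)-\theta\\[1mm]
-2w-\frac12a\theta_1&-bw-\frac12a\theta_2&-t(9-t^2)+\frac12a\theta
\end{pmatrix}.$$
Equation \eqref{norm} says that the convex function
$$G(\theta_1,\theta_2)=\sum_kY_{kk}^2+3\sum_{i\ne k}Y_{ik}^2-162b^2w$$
vanishes at a point of the triangle \eqref{triangle}. Expanding, we find
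\begin{align*}
G(0,0)&=-972t-486t^2-216t^3-36t^4+36t^5+10t^6\ <\ -972t-486t^2,\\
G(\theta_1,0)&=G(0,0)+(108-36t-20t^3-4t^4)\theta_1+(8+2t^2)\theta_1^2,\\
G(0,\theta_2)&=G(0,0)+(54-36t-36t^2-20t^3-10t^4)\theta_2+\tfrac12(13+2t+5t^2)\theta_2^2.
\end{align*}
At the vertex $(9t-6t^2,0)$ this gives
$$G<-972t-486t^2+108(9t-6t^2)+810t^2=-324t^2<0.$$
At the vertex $(0,(18t-12t^2)/b)$, using $13+2t+5t^2\le13b$, it gives
$$G<-972t-486t^2+\frac{54(18t-12t^2)}b+\frac{2106t^2}b=486t^2\Big(\frac1b-1\Big)<0.$$
So $G$ is negative at all three vertices, and hence on the whole triangle. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem 1.2}

Let $M^3\subset S^4$ be a solution with constant $s$. If $s\le3$, then \eqref{s1} gives $\n A=0$, so the principal curvatures are constant.

Suppose that $s>3$. By Corollary \ref{uniform}, the normalized formal solutions with this constant form a nonempty compact set, on which $|f|$ attains its minimum and its maximum. Each extremal element converges to an actual solution. Every point of that solution again defines a normalized formal solution with constant $s$, so $|f|$ has a local extremum at the origin. We choose the unit normal so that $f\ge0$ there.

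If the minimum were positive, \eqref{crit} would give $\Delta f<0$ at a local minimum of $f$. So the minimum is zero, and Lemma \ref{zero} gives $s\ge6$. By Lemma \ref{max}, the maximum is zero as well. Hence $f\equiv0$ on $M$, and the principal curvatures are again constant. Cartan's classification completes the proof. \qed

\section{The values of $|B|^2$ and the proof of Theorem 1.3}

\subsection{Semialgebraicity and finite determination}

Let $(Z_j,\phi_j)$ be the finitely many families of Proposition \ref{families}. By property (b), every formal solution converges. Hence
$$\cS_{n,m}=\bigcup_j(s\circ\phi_j)\big(Z_j(\R)\big).$$
By property (a) and the Tarski--Seidenberg theorem \cite{BCR}, this set is semialgebraic and defined over $\Q$. So it is a finite union of points and intervals, with algebraic boundary points. It is closed by the compactness in Corollary \ref{uniform}. This proves (i).

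For each pair $i,j$, consider the sets
$$\{(z,z')\in Z_i(\R)\times Z_j(\R):\ \phi_i(z)=\phi_j(z')\text{ on }\cR_k\},\qquad k\ge2.$$
By (a), they form a decreasing sequence of Zariski closed subsets of $Z_i(\R)\times Z_j(\R)$, which must stabilize. There are only finitely many pairs. So there is $k$ such that two formal solutions which agree on $\cR_k$ are equal. Since $s$ is determined by the second order jet and solutions are analytic, this proves (ii).

\subsection{The first gap}

Let $n\ge3$, and let $M$ be a solution with constant $s<n$. Each $A^\alpha$ is trace free, so $|A^\alpha v|^2\le\frac{n-1}n|A^\alpha|^2$ for a unit vector $v$. By the Gauss equation, the complete extension $\hat M$ of Theorem \ref{A} satisfies
$$\operatorname{Ric}(v,v)=n-1-\sum_\alpha|A^\alpha v|^2\ge(n-1)\Big(1-\frac sn\Big)>0.$$
By Myers' theorem, $\hat M$ is compact. After a totally geodesic inclusion we may assume $m\ge2$. The theorem of Ge--Jia--Li \cite[Theorem 1.2 and Remark 1.3]{GJL} states that a closed minimal submanifold with $n\ge3$ and $m\ge2$ is totally geodesic or satisfies $\max|B|^2\ge n$. Hence $s=0$. This proves (iii) and completes the proof of Theorem \ref{C}. \qed

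\begin{rem}
Intervals do occur in Theorem \ref{C}. The compact examples of Firester--Tsiamis in $S^7$ have values dense in $(3,4)$; see \cite[Remark 1.4]{GJL}. Since $\cS_{3,4}$ is closed, it contains $[3,4]$. By contrast, Theorem \ref{B} gives $\cS_{3,1}=\{0,3,6\}$.
\end{rem}

\end{document}
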